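\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\V}{\operatorname{Vol}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{deph}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Liouville theorem for scale invariant p-Laplace equations]{Sharp Liouville theorem for scale invariant p-Laplace equations on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a class of scale invariant equations $\Delta_pu+f(u,\abs{\nabla u})=0$, we prove that either $\R^n$ carries a nonconstant positive solution which is radial or one dimensional, or all positive solutions satisfy a Cheng--Yau estimate on every $n$-manifold with Ricci curvature bounded below. The tool is a gradient comparison with a one dimensional model. We then determine the exact range of the Liouville theorem for $f=u^s\abs{\nabla u}^q$, a problem left open by Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron, and we show that the Chipot--Weissler equation has a positive entire solution only if it has a radial one.
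\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq2$, and for $p>1$ let $\Delta_pu=\dive(\abs{\nabla u}^{p-2}\nabla u)$. We study the positive solutions of
\begin{gather}\label{eq_main}
\Delta_pu+f(u,\abs{\nabla u})=0
\end{gather}
when the equation is invariant under a scaling. The two standard examples are
\begin{gather}
\Delta_pu+u^s\abs{\nabla u}^q=0\ ,\qquad q<p\ ,\quad s+q>p-1\ ,\label{eq_prod}\\
\Delta_pu+u^s+b\abs{\nabla u}^{\frac{ps}{s+1}}=0\ ,\qquad s>p-1\ ,\quad b\in\R\ .\label{eq_sum}
\end{gather}
The \emph{Liouville property} holds on $M$ if every positive solution defined on all of $M$ is constant. We will show that it holds on every manifold with $\Ric\geq0$ as soon as it holds for radial and one dimensional functions on $\R^n$. For \eqref{eq_prod}, this happens exactly when
\begin{gather}\label{eq_range}
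q\geq p-1\qquad\text{or}\qquad (n-p)s+(n-1)q<(p-1)\left(n+\frac{p-q}{p-1-q}\right)\ .
\end{gather}

When $q=0$, condition \eqref{eq_range} says that $s$ is below the Sobolev exponent. The Liouville theorem is then due to Gidas and Spruck \cite{GS} for $p=2$, and to Serrin and Zou \cite{SZ} for the $p$-Laplacian on $\R^n$. Logarithmic gradient estimates on manifolds in this range were obtained by Lu \cite{Lu} for $p=2$, and by He, Sun and Wang \cite{HSW} for general $p$.

The case $p=2$, $s\geq0$, $0\leq q<2$ of \eqref{eq_prod} was studied by Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite{BGV1}. They found that nonconstant positive radial solutions exist precisely when \eqref{eq_range} fails. For general solutions and $q>0$ they proved the Liouville property in a smaller region, and it remained open whether the radial threshold is the true one. Ma and Wu \cite{MW} enlarged the region and reached the threshold for $q\leq1/(n-1)$. Dou, Shi, Wu and Zhu \cite{DSWZ} proved Liouville theorems on manifolds, and classified the solutions on the threshold in low dimension. Partial results for general $p$ are in \cite{CHZ}, and the different regime $q\geq p$ is treated in \cite{FPS,BV}. We know of no earlier proof covering all of \eqref{eq_range}, even for the Laplacian on $\R^n$.

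Equation \eqref{eq_sum} was introduced, for $p=2$ and $b<0$, by Chipot and Weissler \cite{CW}. Its radial solutions are analyzed in \cite{CW,BGV3}. Without symmetry, nonexistence was proved in \cite{BGV2} for large $b>0$, and for small $\abs b$ if $s$ is subcritical. It was proved in \cite{MWZ} for all $b>0$ if $s$ is at most the Sobolev exponent. As far as we know, it was not known whether a positive entire solution can exist for parameters which admit no radial one.

To explain our method, we recall what the classical Bernstein argument gives.

\begin{lemma}\label{lemma_old}
Let $\Ric\geq0$ and $s+q<p-1+\frac{4(p-1)}{n-1}$. If $u$ is a positive solution of \eqref{eq_prod}, then $\abs{\nabla\log u}$ has no positive local maximum.
\end{lemma}

\begin{proof}[Sketch of the proof]
Let $F=u^{s+1}\abs{\nabla u}^{q-p}$. At such a maximum, the level set of $u$ has mean curvature $(p-1+F)\abs{\nabla\log u}$, and the Bochner formula gives
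\begin{gather*}
(p-1+F)^2\leq(n-1)(s+q-p+1)F\ .
\end{gather*}
In the stated range no $F>0$ satisfies this inequality.
\end{proof}

This argument compares $\abs{\nabla u}$ with linear functions of $u$, which have little to do with the equation. The same loss occurs in estimates for the first eigenvalue. There it was removed by Kr\"oger \cite{Kr}, by Bakry and Qian \cite{BQ} and, for the $p$-Laplacian, by Valtorta \cite{Va}. Their idea is to compare $\abs{\nabla u}$ with the slope of a one dimensional model at the point where the model takes the same value as $u$. The model is an ODE whose damping term solves a Riccati equation, and the comparison follows from a Bochner formula and the maximum principle. (For undamped models see also Modica \cite{Mo}.) We take this idea from \cite{Va}, along with the use of the linearized $p$-Laplacian and the choice of a weight through a first order differential inequality.

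Two new difficulties arise here. The solution may be unbounded, so no single model covers its range. Constants may be solutions, so the comparison has to ignore the critical points of $u$. We deal with the first by using all the rescalings of one model curve at once. We deal with the second by bending that curve until both its ends are linear. The main point is that this can be done whenever the model solution reaches zero. To localize the estimate under a Ricci bound alone we use Moser's iteration, as Wang and Zhang \cite{WZ} did for $p$-harmonic functions.

Our assumptions on $f$ are the following. There are $\mu>0$, $q<p$ and $F\in C^\infty(\R)$ such that, for $t,z>0$,
\begin{gather}\label{eq_F1}
f(t,z)=\frac{z^p}{t}\,F\left(\log\frac{t^{1+\mu}}{z}\right)\ ,
\end{gather}
and
\begin{gather}\label{eq_F2}
\lim_{\tau\to-\infty}(\abs F+\abs{F'})=0\ ,\qquad F>0\ \text{ near }+\infty\ ,\qquad\lim_{\tau\to+\infty}\frac{F'}{F}=p-q\ .
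\end{gather}
Condition \eqref{eq_F1} is the invariance under $u\mapsto\lambda^{1/\mu}u(\lambda\,\cdot)$. Condition \eqref{eq_F2} says that $f$ grows more slowly than $z^p$ for large $z$, and is positive and of order $q$ for small $z$. No sign is imposed in between. The two examples correspond to
\begin{align*}
&F=e^{(p-q)\tau}\ ,&&\mu=\tfrac{s+1}{p-q}-1&&\text{for \eqref{eq_prod}},\\
&F=e^{p\tau}+b\,e^{p\tau/(s+1)}\ ,&&\mu=\tfrac{s+1}{p}-1\ ,\quad q=0&&\text{for \eqref{eq_sum}}.
\end{align*}

In Section \ref{sec_1d} we reduce the one dimensional equation to a planar system, and in Section \ref{sec_boch} we write the $p$-Bochner formula in the same variables. Section \ref{sec_comp} proves the gradient comparison, assuming the existence of a certain curve in the phase plane. That curve is built in Section \ref{sec_model}. The last two sections prove the following results.

\begin{teo}\label{teo_main}
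Let $n\geq2$, $p>1$, and let $f$ satisfy \eqref{eq_F1} and \eqref{eq_F2}. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] There is $C=C(n,p,f)$ such that, on every complete $n$-manifold with $\Ric\geq-(n-1)K$, $K\geq0$, every positive solution of \eqref{eq_main} in a ball $B(x,R)$ satisfies
\begin{gather}\label{eq_CY}
\frac{\abs{\nabla u}}{u}(x)\leq C\left(\frac1R+\sqrt K\right)\ .
\end{gather}
In particular, the Liouville property holds whenever $\Ric\geq0$.
\item[(b)] Equation \eqref{eq_main} has a bounded nonconstant positive solution on $\R^n$ which is a nonincreasing function of $\abs x$ or of $x_1$. It can be taken radial if $q<p-1$, and it is a weak solution if $f$ extends continuously to $z=0$.
\end{enumerate}
\end{teo}

\begin{teo}\label{teo_prod}
For equation \eqref{eq_prod}, alternative {\rm(a)} holds if and only if \eqref{eq_range} does.
\end{teo}

\begin{cor}\label{cor_sum}
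Suppose that \eqref{eq_sum} has no positive radial weak solution on $\R^n$. Then every positive weak solution in a ball $B(x,R)$ as in {\rm(a)} satisfies \eqref{eq_CY} and
\begin{gather*}
u(x)\leq C\left(\frac1R+\sqrt K\right)^{\frac{p}{s+1-p}}\ .
\end{gather*}
In particular, \eqref{eq_sum} has no positive weak solution on any complete $n$-manifold with $\Ric\geq0$.
\end{cor}

\subsection{Notation}
A \emph{positive solution} of \eqref{eq_main} is a positive $C^1$ function which is smooth and satisfies the equation on the set $\{\nabla u\neq0\}$. Weak solutions are always assumed to be $C^1$. A positive weak solution is a solution in our sense, by \cite{To} and Schauder theory. The letters $c,C$ denote positive constants depending only on $n,p,f$. A dot is a derivative in the real variable $r$, and a prime is a derivative in $\tau$.

\section{One dimensional equation}\label{sec_1d}

Let $T$ be either $0$ on $\R$ or $\frac{n-1}{r}$ on $(0,\infty)$. In both cases $\dot T=-T^2/(n-1)$. A positive function $U(r)$ with $z=-\dot U>0$ gives a one dimensional, respectively radial, solution of \eqref{eq_main} on a subset of $\R^n$ if and only if
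\begin{gather}\label{eq_ode}
\frac{d}{dr}z^{p-1}+Tz^{p-1}=f(U,z)\ .
\end{gather}
We use the variables
\begin{gather*}
L=\frac zU\ ,\qquad\tau=\mu\log U-\log L\ ,\qquad H=\frac TL\ ,
\end{gather*}
and the two functions on the $(\tau,H)$ plane
\begin{gather}\label{eq_sigma}
\sigma=\frac{H-F(\tau)}{p-1}-1\ ,\qquad\kappa=\mu-\sigma\ .
\end{gather}
By \eqref{eq_F1}, equation \eqref{eq_ode} reads
\begin{gather}\label{eq_z}
(p-1)\frac{\dot z}{z}=-T+LF(\tau)\ ,
\end{gather}
and therefore
\begin{gather}\label{eq_sys}
\dot L=-\sigma L^2\ ,\qquad\dot\tau=-\kappa L\ ,\qquad\dot H=-LH\left(\frac H{n-1}-\sigma\right)\ .
\end{gather}
Up to the change of time $L\,dr$, the last two equations form a smooth autonomous system on $\R^2$. In the open set $\cO=\{\kappa>0\}$ its orbits are the graphs of the solutions of
\begin{gather}\label{eq_phase}
H'=\Phi(\tau,H)\ ,\qquad\Phi=\frac H\kappa\left(\frac H{n-1}-\sigma\right)\ .
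\end{gather}
The set $\{\sigma=0\}$ is the graph of
\begin{gather*}
H_0(\tau)=p-1+F(\tau)\ .
\end{gather*}
On and below this graph $\sigma\leq0$ and $\kappa\geq\mu$.

\begin{deph}
A \emph{barrier} is a smooth function $H:\R\to\R$ with graph in $\cO$, equal to $H_0$ outside a compact interval, and such that $H'<\Phi(\tau,H)$ everywhere.
\end{deph}

For a function $H(\tau)$ we evaluate $\sigma$ and $\kappa$ along its graph, and we set
\begin{gather*}
D=\frac{H^2}{n-1}-\sigma H-\kappa H'\ .
\end{gather*}
In $\cO$ this is $\kappa(\Phi-H')$.

\begin{lemma}\label{lemma_ends}
{\rm(i)} There is $\tau_0>0$ such that $H_0'<\Phi(\tau,H_0)$ and $H_0>\frac{p-1}2$ for $\abs\tau\geq\tau_0$, and $F>0$ for $\tau\geq\tau_0$.

{\rm(ii)} If $q<p-1$, we can also arrange that $\epsilon F'>\Phi(\tau,\epsilon F)$ for $\tau\geq\tau_0$, for some $\epsilon\in(0,1)$.

{\rm(iii)} Every barrier satisfies $D\geq c\,(1+H^2+H'^2)$, for some $c>0$ depending on the barrier.
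\end{lemma}

\begin{proof}
For $H=H_0$ we have $D=\frac{(p-1+F)^2}{n-1}-\mu F'$. This tends to $\frac{(p-1)^2}{n-1}$ at $-\infty$. At $+\infty$ the function $F$ grows exponentially and $F'=O(F)$, so $D\sim\frac{F^2}{n-1}$. This proves (i). It also proves (iii), since on a compact interval $D$ is continuous and positive. Finally
\begin{gather*}
\lim_{\tau\to+\infty}\frac{\Phi(\tau,\epsilon F)}{\epsilon F}=1+\frac{\epsilon(p-1)}{(1-\epsilon)(n-1)}\ .
\end{gather*}
If $q<p-1$ and $\epsilon$ is small, this is less than $p-q=\lim F'/F$.
\end{proof}

\section{Linearized p-Laplacian and p-Bochner formula}\label{sec_boch}

In this section $u$ is a positive solution of \eqref{eq_main}, and we work in the set $\{\nabla u\neq0\}$. Let
\begin{gather*}
\nu=\frac{\nabla u}{\abs{\nabla u}}\ ,\qquad h=-\dive\nu\ ,\qquad L=\frac{\abs{\nabla u}}u\ ,\qquad\tau=\mu\log u-\log L\ .
\end{gather*}
Thus $h$ is the mean curvature of the level sets, and it plays the role of $T$. We write $X^\top$ for the component of a vector $X$ orthogonal to $\nu$. Up to the factor $\abs{\nabla u}^{p-2}$, the linearized $p$-Laplacian has coefficients
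\begin{gather*}
A=I+(p-2)\,\nu\otimes\nu\ .
\end{gather*}
The next statement is a form of the $p$-Bochner inequality of \cite[Section 3]{Va}, written in terms of level sets.

\begin{prop}\label{prop_boch}
We have
\begin{gather}
h=(p-1)\,\nu(\log L)+LH_0(\tau)\ ,\label{eq_h}\\
\dive\big((\nabla\log L)^\top\big)+\nu(h)\geq\frac{h^2}{n-1}+\Ric(\nu,\nu)\ .\label{eq_boch}
\end{gather}
\end{prop}

\begin{proof}
We have $\Delta_pu=\dive(\abs{\nabla u}^{p-1}\nu)=\abs{\nabla u}^{p-1}\big((p-1)\nu(\log\abs{\nabla u})-h\big)$. Moreover $f=\abs{\nabla u}^{p-1}LF(\tau)$ and $\nu(\log\abs{\nabla u})=\nu(\log L)+L$. This gives \eqref{eq_h}.

The commutation rule for covariant derivatives yields
\begin{gather*}
\dive(\nabla_\nu\nu)=\nu(\dive\nu)+\operatorname{tr}\big((\nabla\nu)^2\big)+\Ric(\nu,\nu)\ .
\end{gather*}
Here $\nabla_\nu\nu=(\nabla\log\abs{\nabla u})^\top=(\nabla\log L)^\top$. The endomorphism $\nabla\nu$ takes values in $\nu^\perp$, and its restriction to $\nu^\perp$ is symmetric with trace $-h$. Hence $\operatorname{tr}((\nabla\nu)^2)\geq h^2/(n-1)$.
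\end{proof}

We now measure how far $u$ is from following a given curve in the phase plane.

\begin{cor}\label{cor_boch}
Let $H(\tau)$ be a smooth function, and set
\begin{gather*}
W=\nabla\log L-\sigma\,\nabla\log u\ ,\qquad\omega=\langle W,\nu\rangle\ .
\end{gather*}
Then
\begin{multline*}
\dive(AW)\geq DL^2+\Ric(\nu,\nu)\\
+\left[H'+\left(\frac{2(p-1)}{n-1}-p\right)H\right]L\omega-\frac{(n-2)(p-1)^2}{n-1}\,\omega^2\ .
\end{multline*}
\end{cor}

\begin{proof}
Since $\nu(\log u)=L$, we have
\begin{gather*}
W^\top=(\nabla\log L)^\top\ ,\qquad\nu(\log L)=\sigma L+\omega\ ,\qquad\nu(\tau)=\kappa L-\omega\ .
\end{gather*}
By \eqref{eq_h} and \eqref{eq_sigma}, it follows that
\begin{gather*}
h=LH+(p-1)\omega\ ,\qquad\nu(LH)=(\sigma H+\kappa H')L^2+(H-H')L\omega\ .
\end{gather*}
As $AW=W^\top+(p-1)\omega\nu$,
\begin{align*}
\dive(AW)&=\dive(W^\top)+(p-1)\nu(\omega)-(p-1)h\omega\\
&=\dive(W^\top)+\nu(h)-\nu(LH)-(p-1)h\omega\\
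&\geq\frac{h^2}{n-1}+\Ric(\nu,\nu)-\nu(LH)-(p-1)h\omega\ .
\end{align*}
It remains to substitute the expressions for $h$ and $\nu(LH)$.
\end{proof}

\section{Gradient comparison}\label{sec_comp}

Here we assume that a barrier exists. Its construction is postponed to Section \ref{sec_model}. We will use the following mean value inequality, which Saloff-Coste \cite{SC} obtained by Moser's iteration.

\begin{prop}\label{prop_mean}
Let $M^n$ be complete with $\Ric\geq-(n-1)\rho^{-2}$. Let $\cA$ be a measurable field of symmetric endomorphisms with eigenvalues in $[\Lambda^{-1},\Lambda]$. If $v\geq0$ is locally Lipschitz and $\dive(\cA\nabla v)\geq0$ weakly in $B(x,2\rho)$, then
\begin{gather*}
v(x)^2\leq\frac{C(n,\Lambda)}{\V B(x,\rho)}\int_{B(x,\rho)}v^2\ .
\end{gather*}
\end{prop}

\begin{teo}[\textsc{Gradient comparison}]\label{teo_comp}
If a barrier exists, then alternative {\rm(a)} of Theorem \ref{teo_main} holds.
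\end{teo}

\begin{proof}
Fix a barrier $H$. Along its graph $\sigma$ has compact support, and $\kappa$ lies between two positive constants. Hence
\begin{gather*}
\chi(\tau)=-\int_{-\infty}^\tau\frac\sigma\kappa
\end{gather*}
is smooth and bounded. On $\{\nabla u\neq0\}$ define
\begin{gather*}
Y=\log L+\chi(\tau)\ .
\end{gather*}
Since $\nabla\tau=\kappa\nabla\log u-W$, we get
\begin{gather*}
\nabla Y=W+\sigma\nabla\log u-\frac\sigma\kappa\left(\kappa\nabla\log u-W\right)=\frac\mu\kappa\,W\ .
\end{gather*}
So $AW=\cA\nabla Y$, where $\cA=\frac\kappa\mu A$ has eigenvalues in $[\Lambda^{-1},\Lambda]$ for some $\Lambda=\Lambda(n,p,f)$. We set $\cA=I$ at the critical points of $u$.

\medskip\noindent\textsc{The differential inequality.}
By Lemma \ref{lemma_ends}(iii) and Young's inequality, the term with $L\omega$ in Corollary \ref{cor_boch} is at least $-\frac12DL^2-C\omega^2$. Therefore
\begin{gather*}
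\dive(\cA\nabla Y)\geq cL^2-C_1\abs{\nabla Y}^2-(n-1)K\ .
\end{gather*}
Fix $j\geq\max\{1,\Lambda C_1\}$ and let $V=e^{jY}$. Since $\chi$ is bounded,
\begin{gather}\label{eq_VL}
cL^j\leq V\leq CL^j\ .
\end{gather}
Thus $V$ becomes a continuous function on $B(x,R)$ if we set $V=0$ where $\nabla u=0$. On $\{V>0\}$ it is smooth, and
\begin{gather*}
\dive(\cA\nabla V)=jV\left[\dive(\cA\nabla Y)+j\langle\cA\nabla Y,\nabla Y\rangle\right]\geq V\left(2c_2V^{2/j}-C_2K\right)\ .
\end{gather*}

\medskip\noindent\textsc{Localization.}
Let $\rho=\frac13\min\{R,K^{-1/2}\}$, define $V_0>0$ by $c_2V_0^{2/j}=C_2\rho^{-2}$, and set $v=(V-V_0)_+$. The support of $v$ lies in $\{\nabla u\neq0\}$, so $v$ is locally Lipschitz. On $\{v>0\}$ we have
\begin{gather}\label{eq_KO}
\dive(\cA\nabla v)\geq c_2\,v^{1+2/j}\ .
\end{gather}
Testing with $\varphi\min\{v/\delta,1\}$, $\varphi\geq0$, and letting $\delta\to0$ shows that \eqref{eq_KO} holds weakly in $B(x,R)$.

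Let $\eta$ be a Lipschitz cutoff which equals $1$ on $B(x,\rho)$, vanishes outside $B(x,2\rho)$, and has $\abs{\nabla\eta}\leq1/\rho$. Test \eqref{eq_KO} with $v\eta^{2j+2}$ and apply the Cauchy--Schwarz inequality. With $G=v^2\eta^{2j}$, we obtain
\begin{gather*}
c_2\int G^{1+1/j}\leq(j+1)^2\int G\,\langle\cA\nabla\eta,\nabla\eta\rangle\leq\frac C{\rho^2}\int G\ .
\end{gather*}
By H\"older's inequality, $\int G\leq C\rho^{-2j}\V B(x,2\rho)$. The Bishop--Gromov inequality gives $\V B(x,2\rho)\leq C\V B(x,\rho)$, so the mean of $v^2$ on $B(x,\rho)$ is at most $C\rho^{-2j}$. By Proposition \ref{prop_mean},
\begin{gather*}
V(x)\leq V_0+v(x)\leq C\rho^{-j}\ .
\end{gather*}
Together with \eqref{eq_VL} this is \eqref{eq_CY}. For the Liouville property take $K=0$ and let $R\to\infty$.
\end{proof}

\begin{rem}
At a fixed value of $u$, the function $Y$ is increasing in $\abs{\nabla u}$. An upper bound on $Y$ is therefore a comparison of the form $\abs{\nabla u}\leq\phi(u)$. Different levels of $Y$ give the rescalings of one curve $\phi$, and $\phi$ is linear near $0$ and near $\infty$. The range in Lemma \ref{lemma_old} is the one in which $H_0$ itself is a barrier.
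\end{rem}

\section{One dimensional model}\label{sec_model}

We construct one distinguished solution of \eqref{eq_ode}. It will either be entire or produce a barrier. Let $\tau_0$ be as in Lemma \ref{lemma_ends}. For an integer $i>\tau_0$, let $H_i$ be the solution of \eqref{eq_phase} with $H_i(i)=H_0(i)$.

\begin{lemma}\label{lemma_limit}
Each $H_i$ is defined on $[\tau_0,i]$. As $i\to\infty$, the functions $H_i$ decrease to a solution $H_\infty$ of \eqref{eq_phase} on $[\tau_0,\infty)$ with $0\leq H_\infty\leq H_0$. If $q<p-1$, then $H_\infty\geq\epsilon F$.
\end{lemma}

\begin{proof}
We follow $H_i$ in the direction of decreasing $\tau$. On $[\tau_0,\infty)$ the function $H_0$ is a strict supersolution of \eqref{eq_phase} in the backward direction, since $H_0'<\Phi(\tau,H_0)$. The function $0$ is a solution. Hence $0<H_i<H_0$ to the left of $i$, the graph stays in a compact subset of $\cO$, and $H_i$ extends to $[\tau_0,i]$. If $q<p-1$, Lemma \ref{lemma_ends}(ii) gives $H_i>\epsilon F$ in the same way.

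Since $H_{i+1}(i)<H_0(i)=H_i(i)$, uniqueness gives $H_{i+1}<H_i$. On each compact interval the $H_i$ are uniformly Lipschitz, so their limit solves \eqref{eq_phase}.
\end{proof}

If $H_\infty(\tau_0)=0$, take $T=0$ and $r_0=0$. Otherwise take $T=\frac{n-1}r$, and define $r_0>0$ by $T(r_0)=e^{-\tau_0}H_\infty(\tau_0)$. The \emph{model solution} is the solution $U$ of \eqref{eq_ode} with
\begin{gather*}
U(r_0)=1\ ,\qquad z(r_0)=e^{-\tau_0}\ .
\end{gather*}
Let $(r_-,r_+)$ be its maximal interval of existence with $U>0$ and $z>0$, inside the domain of $T$. At $r_0$ its orbit passes through the point $(\tau_0,H_\infty(\tau_0))$.

\begin{lemma}\label{lemma_inner}
As $r\downarrow r_-$, we have $\tau\to+\infty$ and $z\to0$, and $U$ has a finite positive limit. If $q<p-1$, then $T=\frac{n-1}r$ and $r_-=0$.
\end{lemma}

\begin{proof}
For $r\leq r_0$ the orbit lies on the graph of $H_\infty$, where $\sigma\leq0$ and $\kappa\geq\mu$. By \eqref{eq_sys}, $\tau$ increases as $r$ decreases, $L\leq L(r_0)$, and
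\begin{gather*}
\frac{d\log U}{d\tau}=\frac1\kappa\ ,\qquad\frac{dr}{d\tau}=-\frac1{\kappa L}\ ,\qquad L=U^\mu e^{-\tau}\ ,\qquad T=LH_\infty(\tau)\ .
\end{gather*}
If $\tau$ stayed bounded, then $U$ and $L$ would stay between positive constants, and $r$ and $T$ would stay bounded. The solution would then continue past $r_-$. So $\tau\to+\infty$.

If $T=\frac{n-1}r$, then $r_-\geq0$, and the bound on $L$ shows that $U$ is bounded. If $T=0$, then $\kappa=\mu+1+\frac F{p-1}$ grows exponentially in $\tau$, so $1/\kappa$ is integrable and again $U$ is bounded. In both cases $U$ has a finite limit, which is at least $1$, and $z=U^{1+\mu}e^{-\tau}\to0$.

If $q<p-1$, then $T\geq\epsilon\,U^\mu e^{-\tau}F(\tau)$. This tends to $\infty$ because $F'/F\to p-q>1$. Hence $T\neq0$ and $r_-=0$.
\end{proof}

\begin{lemma}\label{lemma_outer}
Suppose that $r_+<\infty$. Then $H_\infty$ extends to a solution of \eqref{eq_phase} on all of $\R$, with graph in $\cO$, and $H_\infty(\tau_1)<H_0(\tau_1)$ for some $\tau_1<-\tau_0$.
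\end{lemma}

\begin{proof}
On $[r_0,r_+)$ we have $U\leq1$ and $0\leq T\leq T(r_0)$. We first show that $L$ is unbounded there. If it were bounded, $U$ would be bounded away from $0$, and $z$ would be bounded above. For $z$ below a fixed positive value we would have $\tau\geq\tau_0$, hence $F>0$, and by \eqref{eq_z} $(p-1)\dot z/z\geq-T(r_0)$. So $z$ would also be bounded away from $0$, contradicting the maximality of $r_+$. Thus $L(r_k)\to\infty$ along some sequence $r_k\to r_+$, and
\begin{gather}\label{eq_seq}
\tau(r_k)\to-\infty\ ,\qquad H(r_k)=\frac{T(r_k)}{L(r_k)}\to0\ .
\end{gather}

Next we show that the orbit never leaves $\cO$. Suppose that $\kappa$ vanishes for the first time at $\bar r$, at the point $P=(\bar\tau,\bar H)$. By Lemma \ref{lemma_inner}, the part of the orbit with $r<\bar r$ is the graph over $(\bar\tau,\infty)$ of an extension of $H_\infty$. The point $P$ is reached in finite time, so it is not an equilibrium. Since $\dot\tau(\bar r)=0$, we get $\dot H(\bar r)\neq0$ and
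\begin{gather*}
\dot\kappa(\bar r)=-\frac{\dot H(\bar r)}{p-1}\neq0\ .
\end{gather*}
So $\kappa<0$ and $\dot\tau>0$ immediately after $\bar r$. The set $\{\kappa<0\}$ lies above $\cO$, so the orbit enters the open set
\begin{gather*}
\Omega=\{(\tau,H):\ \tau>\bar\tau\ ,\ H>H_\infty(\tau)\}\ .
\end{gather*}
The boundary of $\Omega$ consists of the graph of $H_\infty$, the point $P$, and the vertical ray above $P$. The orbit cannot return to the graph or to $P$. Indeed, it has already passed through these points, and it is not periodic because $\tau\to+\infty$ in the past. It cannot reach the ray from inside $\Omega$, because $\kappa<0$ and $\dot\tau>0$ there. So it stays in $\Omega$, which contradicts \eqref{eq_seq}.

Hence the whole orbit is a graph over $\R$ contained in $\cO$. By \eqref{eq_seq} and Lemma \ref{lemma_ends}(i), we can take $\tau_1=\tau(r_k)$ with $k$ large.
\end{proof}

\begin{teo}\label{teo_barrier}
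If $r_+<\infty$, then a barrier exists.
\end{teo}

\begin{proof}
Let $\tau_1$ be as in Lemma \ref{lemma_outer}. Since $H_i(\tau_0)\to H_\infty(\tau_0)$, continuous dependence on the data gives an index $i$ such that $H_i$ extends to $[\tau_1,i]$, with graph in $\cO$ and $H_i(\tau_1)<H_0(\tau_1)$. For small $\delta>0$, the same is true of the solution of
\begin{gather*}
\tilde H'=\Phi(\tau,\tilde H)-\delta\ ,\qquad\tilde H(i)=H_0(i)\ .
\end{gather*}
For $\theta>0$, define a continuous function $H$ by
\begin{gather*}
H=\begin{cases}
H_0&\text{on }(-\infty,\tau_1-\theta]\ ,\\
\text{affine}&\text{on }[\tau_1-\theta,\tau_1]\ ,\\
\tilde H&\text{on }[\tau_1,i]\ ,\\
H_0&\text{on }[i,\infty)\ .
\end{cases}
\end{gather*}
As $\theta\to0$, the slope of the affine piece tends to $-\infty$. Its graph converges to a vertical segment lying on or below the graph of $H_0$, and $\Phi$ is bounded near this compact subset of $\cO$. So, for $\theta$ small, $H'<\Phi(\tau,H)$ on the affine piece. The same inequality holds on the third piece by construction, and on the outer pieces by Lemma \ref{lemma_ends}(i).

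At each of the three corners, both one-sided slopes are strictly less than the value of $\Phi$. Since $\Phi$ is continuous, we can round off the corners in small neighborhoods and keep the strict inequality. The result is a barrier.
\end{proof}

\section{Sharp Liouville theorem}

\begin{proof}[Proof of Theorem \ref{teo_main}]
Alternatives (a) and (b) clearly exclude each other. If $r_+<\infty$, then (a) follows from Theorems \ref{teo_barrier} and \ref{teo_comp}.

Suppose that $r_+=\infty$. By Lemma \ref{lemma_inner}, $U$ is bounded and its derivative tends to $0$ at $r_-$. If $r_-$ is finite, extend $U$ by a constant to $r\leq r_-$. Set $u(x)=U(\abs x)$ if $T\neq0$, and $u(x)=U(x_1)$ if $T=0$. This is a bounded nonconstant positive $C^1$ solution on $\R^n$, and it is radial if $q<p-1$.

Assume now that $f$ extends continuously to $z=0$. The field $\abs{\nabla u}^{p-2}\nabla u$ is continuous and vanishes on the critical set of $u$. If $q<p-1$, this set is the origin. If $q\geq p-1$, it is empty, a point, a ball or a half-space. In the latter case $f(t,0)=0$, because \eqref{eq_F2} gives $f(t,z)=z^{q+o(1)}$ as $z\to0$. In both cases $u$ is a weak solution, and (b) holds.
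\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sum}]
Here $q=0<p-1$ and $f$ is continuous up to $z=0$. So the hypothesis excludes (b), and (a) holds. Let $\rho=\frac12\min\{R,K^{-1/2}\}$ and $t=u(x)$. Applying \eqref{eq_CY} at each point of $B(x,\rho)$, we find that on this ball
\begin{gather*}
ct\leq u\leq Ct\ ,\qquad\abs{\nabla u}\leq\frac{Ct}\rho\ .
\end{gather*}
We must bound $t^{s+1-p}\rho^p$. If this number is larger than a suitable constant, then $\abs b\abs{\nabla u}^{ps/(s+1)}\leq\frac12u^s$ on $B(x,\rho)$. Testing the equation with a cutoff then gives
\begin{gather*}
c\,t^s\,\V B(x,\rho/2)\leq C\,t^{p-1}\rho^{-p}\,\V B(x,\rho)\ .
\end{gather*}
The Bishop--Gromov inequality concludes the proof of the estimate. For the last statement take $K=0$ and let $R\to\infty$.
\end{proof}

\section{Characterization of the exponents}

By the proof of Theorem \ref{teo_main}, alternative (a) holds exactly when $r_+<\infty$. For equation \eqref{eq_prod} this is a question about an ODE. For $p=2$ the answer is in \cite{BGV1}. We give a proof for all $p$, based on the classical Pohozaev identity for radial solutions (see \cite{NS}).

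\begin{proof}[Proof of Theorem \ref{teo_prod}]
Let $U$ be the model solution for $f=t^sz^q$. If $T=0$, then $z$ is increasing by \eqref{eq_ode}, so $r_+<\infty$. By Lemma \ref{lemma_inner}, this case can occur only if $q\geq p-1$. From now on $T=\frac{n-1}r$, so that
\begin{gather}\label{eq_flux}
\frac d{dr}\log\left(r^{n-1}z^{p-1}\right)=U^sz^{q-p+1}\ .
\end{gather}

\medskip\noindent\textsc{Case 1, $q\geq p-1$.}
By Lemma \ref{lemma_inner}, the right hand side of \eqref{eq_flux} is bounded near $r_-\geq0$, while $r^{n-1}z^{p-1}\to0$ there. This is impossible. So $T=0$, and (a) holds.

\medskip\noindent\textsc{Case 2, $q<p-1$.}
Now $r_-=0$. Set
\begin{gather*}
m=p-q>1\ ,\qquad k=\frac{m-1}{p-1}\ ,\qquad N=1+k(n-1)\ .
\end{gather*}
Then $s>m-1>0$ and $\mu=\frac{s+1-m}m$. Since $N-m=k(n-p)$, the second condition in \eqref{eq_range} is equivalent to
\begin{gather}\label{eq_sub}
(s+1)(N-m)<Nm\ ,\qquad\text{that is,}\qquad N<\frac{s+1}\mu\ .
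\end{gather}
From \eqref{eq_flux} and $z(0)=0$ we get
\begin{gather}\label{eq_int}
r^{N-1}z^{m-1}=k\int_0^r\xi^{N-1}U(\xi)^s\,d\xi\ .
\end{gather}
Define
\begin{gather*}
E=r^N\left(\frac{m-1}m\,z^m+\frac k{s+1}\,U^{s+1}\right)-\frac{N-m}m\,r^{N-1}z^{m-1}U\ .
\end{gather*}
Then $E(0)=0$, and by \eqref{eq_int}
\begin{gather*}
\dot E=k\left(\frac N{s+1}-\frac{N-m}m\right)r^{N-1}U^{s+1}\ .
\end{gather*}

Suppose that \eqref{eq_sub} fails, so that $E\leq0$. If $r_+$ were finite, \eqref{eq_int} would show that $z$ has a finite positive limit at $r_+$. By maximality $U(r_+)=0$, and then $E(r_+)>0$. Hence $r_+=\infty$, and (b) holds.

Suppose instead that \eqref{eq_sub} holds, so that $E$ is positive and increasing, and assume that $r_+=\infty$. Since $U$ is decreasing, \eqref{eq_int} gives $z^{m-1}\geq\frac kN\,rU^s$. Integrating this differential inequality, we find $U\leq Cr^{-1/\mu}$. By the mean value theorem, for each integer $i\geq1$ there is $r_i\in[i,2i]$ with
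\begin{gather*}
z(r_i)\leq\frac{U(i)}i\leq Cr_i^{-1-1/\mu}\ .
\end{gather*}
Every term of $E(r_i)$ is then $O(r_i^{N-(s+1)/\mu})$, which tends to $0$ by \eqref{eq_sub}. This is a contradiction. Hence $r_+<\infty$, and (a) holds.
\end{proof}

\begin{rem}
For $q=p-2$, equation \eqref{eq_prod} becomes
\begin{gather*}
\Delta u+(p-2)\nabla^2u(\nu,\nu)+u^s=0\ ,\qquad s>1\ ,
\end{gather*}
on the set $\{\nabla u\neq0\}$. This is the Lane--Emden equation for the normalized $p$-Laplacian. By Theorem \ref{teo_prod}, it has the Liouville property on $\R^n$, and on all complete $n$-manifolds with $\Ric\geq0$, exactly when $(n-p)(s+1)<2(n+p-2)$.
\end{rem}

\begin{thebibliography}{DSWZ}

\bibitem[BQ]{BQ} D. Bakry and Z. Qian, \emph{Some new results on eigenvectors via dimension, diameter, and Ricci curvature}, Adv. Math. \textbf{155} (2000), 98--153.

\bibitem[BV]{BV} M.-F. Bidaut-V\'eron, \emph{Liouville results and asymptotics of solutions of a quasilinear elliptic equation with supercritical source gradient term}, Adv. Nonlinear Stud. \textbf{21} (2021), 57--76.

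\bibitem[BGV1]{BGV1} M.-F. Bidaut-V\'eron, M. Garc\'ia-Huidobro and L. V\'eron, \emph{Estimates of solutions of elliptic equations with a source reaction term involving the product of the function and its gradient}, Duke Math. J. \textbf{168} (2019), 1487--1537.

\bibitem[BGV2]{BGV2} M.-F. Bidaut-V\'eron, M. Garc\'ia-Huidobro and L. V\'eron, \emph{A priori estimates for elliptic equations with reaction terms involving the function and its gradient}, Math. Ann. \textbf{378} (2020), 13--56.

\bibitem[BGV3]{BGV3} M.-F. Bidaut-V\'eron, M. Garc\'ia-Huidobro and L. V\'eron, \emph{Radial solutions of scaling invariant nonlinear elliptic equations with mixed reaction terms}, Discrete Contin. Dyn. Syst. \textbf{40} (2020), 933--982.

\bibitem[CHZ]{CHZ} C. Chang, B. Hu and Z. Zhang, \emph{Liouville-type theorems and existence of solutions for quasilinear elliptic equations with nonlinear gradient terms}, Nonlinear Anal. \textbf{220} (2022), 112873.

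\bibitem[CW]{CW} M. Chipot and F. B. Weissler, \emph{Some blowup results for a nonlinear parabolic equation with a gradient term}, SIAM J. Math. Anal. \textbf{20} (1989), 886--907.

\bibitem[DSWZ]{DSWZ} J. Dou, B. Shi, T. Wu and H. Zhu, \emph{Classification of positive solutions to a class of Laplace equations with a gradient term}, preprint, 2025.

\bibitem[FPS]{FPS} R. Filippucci, P. Pucci and P. Souplet, \emph{A Liouville-type theorem for an elliptic equation with superquadratic growth in the gradient}, Adv. Nonlinear Stud. \textbf{20} (2020), 245--251.

\bibitem[GS]{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem[HSW]{HSW} J. He, L. Sun and Y. Wang, \emph{Optimal Liouville theorems for the Lane--Emden equation on Riemannian manifolds}, preprint, 2024.

\bibitem[Kr]{Kr} P. Kr\"oger, \emph{On the spectral gap for compact manifolds}, J. Differential Geom. \textbf{36} (1992), 315--330.

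\bibitem[Lu]{Lu} Z. Lu, \emph{Logarithmic gradient estimate and universal bounds for semilinear elliptic equations revisited}, preprint, 2023.

\bibitem[MW]{MW} X.-N. Ma and W. Wu, \emph{Liouville theorem for elliptic equations with a source reaction term involving the product of the function and its gradient in $\R^n$}, preprint, 2023.

\bibitem[MWZ]{MWZ} X.-N. Ma, W. Wu and Q. Zhang, \emph{Liouville theorem for elliptic equations involving the sum of the function and its gradient in $\R^n$}, preprint, 2023.

\bibitem[Mo]{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

\bibitem[NS]{NS} W.-M. Ni and J. Serrin, \emph{Nonexistence theorems for singular solutions of quasilinear partial differential equations}, Comm. Pure Appl. Math. \textbf{39} (1986), 379--399.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992), 417--450.

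\bibitem[SZ]{SZ} J. Serrin and H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. \textbf{189} (2002), 79--142.

\bibitem[To]{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem[Va]{Va} D. Valtorta, \emph{Sharp estimate on the first eigenvalue of the $p$-Laplacian}, Nonlinear Anal. \textbf{75} (2012), 4974--4994.

\bibitem[WZ]{WZ} X. Wang and L. Zhang, \emph{Local gradient estimate for $p$-harmonic functions on Riemannian manifolds}, Comm. Anal. Geom. \textbf{19} (2011), 759--771.

\end{thebibliography}

\end{document}
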